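\documentclass[11pt]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Explicit triangle-free graphs with nearly optimal independence number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Random constructions show that a triangle-free graph on $N$ vertices need not contain an independent set of size much larger than $\sqrt{N}$. Finding such graphs explicitly is an old problem, and the bound $O(N^{2/3})$ obtained by Alon in 1994 is the limit of spectral methods. We give three explicit constructions.

First, we construct triangle-free graphs with independence number $N^{1/2+o(1)}$, in which adjacency can be decided in time polylogarithmic in $N$. This gives a constructive proof of $R(3,t)\geq t^{2-o(1)}$, and the exponent is best possible.

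Second, for every fixed graph $F$ with at least one edge, we construct graphs with the same clique number as $F$ in which every set of $N^{1/2+o(1)}$ vertices contains an induced copy of $F$. The exponent is again best possible.

Third, for large fixed $s$, we give a deterministic polynomial-time construction showing that $R(s,t)\geq t^{\Omega(\log s)}$.

The proofs combine parallel classes of flats in a grid, strict convexity, and a counting argument on prefixes.
\end{abstract}

\section{Introduction} \label{sec:intro}

The \emph{Ramsey number} $R(s,t)$ is the least $N$ such that every $K_s$-free graph on $N$ vertices has an independent set of size $t$. Estimating it is a \emph{subset selection problem}: we are given a structure that avoids one configuration, and we look for a large subset that avoids another. In such problems the hardest known instances are usually random, and it is often much more difficult to describe one.

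Balogh, Clemen, Dumitrescu, and Liu~\cite{BCDL} recently studied subset selection in planar point sets. Their key step, which refines the work of Balogh and Solymosi~\cite{BS18}, is a balanced supersaturation lemma~\cite[Lemma~11]{BCDL}. They cover a grid by many classes of parallel lines and keep only a matching of collinear triples on each line. The pigeonhole principle, applied to each class, still finds edges in every large set, while the edges that are kept overlap very little. They then restrict the possible independent sets over many rounds of the container method and pass to a random subset.

Our construction of Ramsey graphs resembles their key step in outline. We cover a grid by classes of parallel flats, keep only a blow-up of a fixed graph on each flat, and use the pigeonhole principle in each class. The classes are arranged so that the independent sets can be analyzed by direct counting. As a result, neither the container lemma nor the random subset is needed.

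A family of graphs $G_N$ on $[N]$ is \emph{strongly explicit} if a deterministic algorithm decides adjacency in $G_N$ in time $(\log N)^{O(1)}$. We write $\alpha(G)$ and $\omega(G)$ for the independence and clique numbers of $G$. Logarithms are to base $2$, and
\[
\eps(N):=\left(\frac{\log\log N}{\log N}\right)^{1/3}.
\]

\subsection{Selecting an independent set in a triangle-free graph}

Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS80} and Kim~\cite{Kim95} proved that $R(3,t)=\Theta(t^2/\log t)$. Kim's lower bound is probabilistic, and the following question has been studied since the work of Erd\H{o}s~\cite{Erd66}; see also~\cite{CG98}.

\begin{question} \label{q:main}
How large a lower bound on $R(3,t)$ can be obtained by an explicit construction?
\end{question}

Erd\H{o}s~\cite{Erd66} obtained $\Omega(t^{1.13})$, Chung, Cleve, and Dagum~\cite{CCD93} obtained $\Omega(t^{1.29})$, and Alon~\cite{Alo94} obtained $\Omega(t^{3/2})$. Codenotti, Pudl\'ak, and Resta~\cite{CPR00} and Kostochka, Pudl\'ak, and R\"odl~\cite{KPR10} reached the same bound by different constructions. To the best of our knowledge, the exponent $3/2$ has not been improved; see, e.g., the account in~\cite{ST21}.

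There is a barrier at this exponent. By results of Kashin and Konyagin~\cite{KK81} and Lov\'asz~\cite{Lov79}, the theta function of every triangle-free graph on $N$ vertices is $\Omega(N^{2/3})$. Hence neither the theta function nor Hoffman's eigenvalue bound can certify a smaller independence number.

We determine the exponent in Question~\ref{q:main}.

\begin{theorem} \label{thm:triangle}
There is a strongly explicit family of triangle-free graphs $G_N$ on $N$ vertices with
\begin{equation}
\alpha(G_N)\leq N^{1/2+O(\eps(N))}.
\end{equation}
In particular, these graphs show that $R(3,t)\geq t^{2-o(1)}$.
\end{theorem}

The graphs in~\cite{KPR10} also show that $R(4,t)=\Omega(t^{8/5})$ and $R(5,t)=\Omega(t^{5/3})$. Theorem~\ref{thm:triangle} improves these constructive bounds as well.

\subsection{Selecting an $F$-free subset}

Erd\H{o}s and Rogers~\cite{ER62} asked how large a $K_s$-free set of vertices can be found in every $K_{s+1}$-free graph on $N$ vertices. For fixed $s$ the answer is $N^{1/2+o(1)}$. The upper bound is due to Wolfovitz~\cite{Wol13} for $s=3$ and to Dudek, Retter, and R\"odl~\cite{DRR14} in general. Mubayi and Verstraete~\cite{MV24} obtained the same exponent for $F$-free sets in triangle-free graphs, where $F$ is any fixed triangle-free graph with an edge. All these constructions are random.

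We obtain the same exponent explicitly, for every $F$.

\begin{theorem} \label{thm:F}
For every graph $F$ with at least one edge, there are a constant $C$ and a strongly explicit family of graphs $G_N$ on $N$ vertices with the following properties for all large $N$.
\begin{enumerate}
\item $\omega(G_N)\leq\omega(F)$.
\item Every set of at least $N^{1/2+C\eps(N)}$ vertices contains an induced copy of $F$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:triangle} is the case $F=K_2$. The exponent $1/2$ is optimal for every $F$. Indeed, if $\omega(G)\leq\omega(F)$, then no neighborhood in $G$ contains a copy of $F$, and $G$ has either a neighborhood or an independent set of size $\lfloor\sqrt N\rfloor$.

The closest earlier construction is that of Mubayi and Verstraete~\cite{MV24}. They take a system of lines without triangles, built in the manner of Behrend~\cite{Beh46} and Ruzsa and Szemer\'edi~\cite{RS78}, and place a random blow-up of $F$ on each line. Random blow-ups on lines were used earlier by Dudek and R\"odl~\cite{DR11}. We use Behrend's convexity argument for the same purpose as in~\cite{MV24}.

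The new ingredient is the way in which the random choices are removed. A vertex is a word. Each parallel class depends only on a prefix of the word, and the blow-up is determined by the next letter. In a set without a copy of $F$, only a few prefixes can then have many continuations. This count is related in spirit to the independence bound in~\cite{CPR00,KPR10} and to the use of next-symbol predictors in the theory of extractors~\cite{SU05}.

\subsection{Selecting an independent set in a $K_s$-free graph}

For large fixed $s$, random graphs show that $R(s,t)\geq t^{\Omega(s)}$. Alon and Pudl\'ak~\cite{AP01} gave an explicit construction with exponent $\Omega(\sqrt{\log s/\log\log s})$. The largest constructive exponent that we know of has order $\log s/\log\log s$ and is due to Ihringer and Mattheus~\cite{IM}. Our counting argument gives an exponent of order $\log s$.

\begin{theorem} \label{thm:Ks}
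Fix an integer $r\geq2$ and let $s=64^r$. There is a deterministic algorithm that, given $N$, runs in time polynomial in $N$ and outputs a $K_s$-free graph $G$ on $N$ vertices with
\begin{equation}
\alpha(G)=O(N^{2/r}\log N).
\end{equation}
In particular, these graphs show that $R(s,t)\geq t^{(\log s)/12-o(1)}$.
\end{theorem}

Here the degree of the polynomial depends on $s$. Unlike the earlier algebraic constructions, the graph is found by a search, and we do not claim that it is strongly explicit.

The paper is organized as follows. Section~\ref{sec:count} contains the counting lemma on which all three theorems rest. In Section~\ref{sec:construction} we prove Theorem~\ref{thm:F}, and with it Theorem~\ref{thm:triangle}. Theorem~\ref{thm:Ks} is proved in Section~\ref{sec:Ks}, and Section~\ref{sec:consequences} gives two applications to colorings.

\section{Selecting an $F$-free subset: the counting lemma} \label{sec:count}

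Fix a graph $F$ with $f\geq2$ vertices. A family of maps $h_1,\dots,h_\kappa\colon Z\to V(F)$ is \emph{perfect} if every $f$-element subset of $Z$ is mapped onto $V(F)$ by some $h_j$. For $Z=\{0,1\}^k$ and $F=K_2$, the $k$ coordinate functions form a perfect family. In general we use the following standard one.

\begin{lemma} \label{lem:perfect}
Let $Z=\{0,1\}^k$. The maps $z\mapsto g(z_{i_1},\dots,z_{i_{f-1}})$, where $i_1,\dots,i_{f-1}\in[k]$ and $g\colon\{0,1\}^{f-1}\to V(F)$, form a perfect family with $\kappa=k^{f-1}f^{2^{f-1}}$ members.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:perfect}]
Consider $f$ distinct strings. As long as two of them agree on all positions chosen so far, choose a position in which these two differ. Each step increases the number of distinct restrictions, so at most $f-1$ positions distinguish all the strings. Pad the list of positions by repetitions, and let $g$ send the $f$ restrictions to distinct vertices of $F$.
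\end{proof}

We now describe the common form of our graphs. Let $Y$ and $Z$ be finite sets, let $B$ be a positive integer, and let $h_1,\dots,h_\kappa$ be a perfect family on $Z$. The vertex set is
\[
V:=Y\times Z^B.
\]
For $v=(y,x_1,\dots,x_B)\in V$ and $0\leq b\leq B$, the \emph{$b$-prefix} of $v$ is $(y,x_1,\dots,x_b)$. A \emph{stage} is a pair $\sigma=(b,j)\in[B]\times[\kappa]$. Suppose that for each stage $\sigma=(b,j)$ we are given a map $\pi_\sigma$, defined on the $(b-1)$-prefixes, that takes at most $W$ values. We write
\[
\pi_\sigma(v):=\pi_\sigma(y,x_1,\dots,x_{b-1})\quad\text{and}\quad \ell_\sigma(v):=h_j(x_b),
\]
and call $\ell_\sigma(v)$ the \emph{$\sigma$-label} of $v$. Two vertices $u,v$ form a \emph{$\sigma$-edge} if
\begin{enumerate}
\item[(E1)] their $(b-1)$-prefixes are distinct;
\item[(E2)] $\pi_\sigma(u)=\pi_\sigma(v)$;
\item[(E3)] $\ell_\sigma(u)$ and $\ell_\sigma(v)$ are adjacent in $F$.
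\end{enumerate}
Let $G$ be the graph on $V$ whose edges are the $\sigma$-edges, over all stages $\sigma$. A \emph{$\sigma$-copy} is a set of $f$ vertices that pairwise satisfy (E1) and (E2) and have distinct $\sigma$-labels. The $\sigma$-edges inside a $\sigma$-copy form a graph isomorphic to $F$.

The next lemma holds for every choice of the maps $\pi_\sigma$.

\begin{lemma} \label{lem:count}
If $S\subseteq V$ contains no $\sigma$-copy for any stage $\sigma$, then
\begin{equation}
|S|\leq(f-1)^B\left(|Y|+B\kappa W|Z|\right).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $S_b$ be the set of $b$-prefixes of the members of $S$, so that $S_0\subseteq Y$ and $S_B=S$. Fix $b\in[B]$. The \emph{continuations} of $p\in S_{b-1}$ are the elements $z\in Z$ with $(p,z)\in S_b$. For $\sigma=(b,j)$, call $p$ \emph{$\sigma$-rich} if $h_j$ maps its continuations onto $V(F)$.

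Suppose that $f$ distinct $\sigma$-rich prefixes have the same value of $\pi_\sigma$, and index them as $p_a$ with $a\in V(F)$. For each $a$, some vertex of $S$ has prefix $p_a$ and $\sigma$-label $a$. These $f$ vertices form a $\sigma$-copy, a contradiction. By the pigeonhole principle, there are therefore at most $(f-1)W$ prefixes that are $\sigma$-rich.

Since the family is perfect, a prefix with at least $f$ continuations is $(b,j)$-rich for some $j$. Thus at most $\kappa(f-1)W$ members of $S_{b-1}$ have $f$ or more continuations, and each of these has at most $|Z|$. Hence
\begin{equation}
|S_b|\leq(f-1)|S_{b-1}|+(f-1)\kappa W|Z|.
\end{equation}
Induction on $b$ gives $|S_b|\leq(f-1)^b(|Y|+b\kappa W|Z|)$.
\end{proof}

It remains to choose the maps $\pi_\sigma$ so that $G$ has no large clique.

\section{Selecting an $F$-free subset: the construction} \label{sec:construction}

In this section we prove Theorem~\ref{thm:F}. All implied constants may depend on $F$.

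Let $r\geq2$ be an integer, and set $m=\lceil r\log r\rceil$, $M=2^m$, and $B=r$. The alphabet is the following set of lattice points on a paraboloid:
\begin{equation}
Z:=\left\{(a,\|a\|^2):\,a\in\{0,\dots,M-1\}^r\right\}\subseteq\ZZ^{r+1}.
\end{equation}
We identify $Z$ with $\{0,1\}^{mr}$ by writing the coordinates of $a$ in binary, and take the perfect family from Lemma~\ref{lem:perfect}. There are $K:=r\kappa$ stages. Number them, and let $\lambda_\sigma\in[K]$ be the number of the stage $\sigma$. Thus the integers $\lambda_\sigma$ are distinct and nonzero. Finally, let
\begin{equation}
Q:=\{0,\dots,KM-1\}^r\times\{0,\dots,KrM^2-1\}\subseteq\ZZ^{r+1}\quad\text{and}\quad Y:=Q^r.
\end{equation}

A vertex is now a tuple $v=(y_1,\dots,y_r,x_1,\dots,x_r)$ with $y_i\in Q$ and $x_i\in Z$. We write $y_i(v)$ and $x_i(v)$ for its entries. For $\sigma=(b,j)$, define
\begin{equation} \label{eq:pi}
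\pi_\sigma(v):=(y_1-\lambda_\sigma x_1,\;\dots,\;y_{b-1}-\lambda_\sigma x_{b-1},\;y_b,\;\dots,\;y_r).
\end{equation}
This depends only on the $(b-1)$-prefix of $v$, and its level sets lie in parallel flats. Each of the first $r$ coordinates of $y_i-\lambda_\sigma x_i$ has absolute value less than $KM$, and the last has absolute value less than $KrM^2$. So $\pi_\sigma$ takes at most
\begin{equation}
W:=\left(2^{r+1}|Q|\right)^r
\end{equation}
values. Let $G$ be the resulting graph, as defined in Section~\ref{sec:count}.

\begin{lemma} \label{lem:structure}
We have $\omega(G)\leq\omega(F)$, and every $\sigma$-copy induces a copy of $F$ in $G$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Let $uv$ be a $\tau$-edge, where $\tau=(b,j)$. By (E2) and~\eqref{eq:pi},
\begin{equation} \label{eq:slope}
y_i(u)-y_i(v)=\lambda_\tau\bigl(x_i(u)-x_i(v)\bigr)\quad\text{for every } i<b,
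\end{equation}
and $y_i(u)=y_i(v)$ for every $i\geq b$. If $x_i(u)=x_i(v)$ held for all $i<b$, then $u$ and $v$ would have the same $(b-1)$-prefix, contrary to (E1). Hence
\begin{equation} \label{eq:differ}
x_i(u)\neq x_i(v)\quad\text{for some } i<b.
\end{equation}

\begin{claim} \label{claim:two}
If $uv$ is a $\tau$-edge and $\sigma\neq\tau$, then $\pi_\sigma(u)\neq\pi_\sigma(v)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:two}]
Take $i$ as in~\eqref{eq:differ}. If $\pi_\sigma(u)=\pi_\sigma(v)$, then the $i$-th entry of~\eqref{eq:pi} gives
\[
y_i(u)-y_i(v)=\lambda\bigl(x_i(u)-x_i(v)\bigr)
\]
for some $\lambda\in\{0,\lambda_\sigma\}$. Comparing this with~\eqref{eq:slope} yields $\lambda=\lambda_\tau$, which is impossible.
\end{proof}

In particular, every edge of $G$ belongs to exactly one stage.

\begin{claim} \label{claim:three}
The three edges of a triangle in $G$ belong to the same stage.
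\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:three}]
If two of the edges belong to a stage $\sigma$, then $\pi_\sigma$ is constant on the triangle. By Claim~\ref{claim:two}, the third edge belongs to $\sigma$ as well.

Suppose now that the edges $uv$, $vw$, $wu$ belong to distinct stages, with numbers $\lambda_1,\lambda_2,\lambda_3$, respectively. We may assume that the stage $(b,j)$ of $uv$ has the smallest first coordinate among the three. By~\eqref{eq:differ}, there is $i<b$ with $x_i(u)\neq x_i(v)$. For this $i$, equation~\eqref{eq:slope} applies to all three edges. Adding the three equations, we obtain
\begin{equation}
(\lambda_1-\lambda_3)\,x_i(u)+(\lambda_2-\lambda_1)\,x_i(v)+(\lambda_3-\lambda_2)\,x_i(w)=0.
\end{equation}
The coefficients are nonzero and their sum is zero. Therefore one of the points $x_i(u),x_i(v),x_i(w)$ is a convex combination of the other two, with positive weights. All three lie on the graph of the strictly convex function $a\mapsto\|a\|^2$, so they are equal. This contradicts the choice of $i$.
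\end{proof}

By Claim~\ref{claim:three}, any two edges of a clique that share a vertex belong to the same stage. Hence all edges of the clique belong to a single stage $\sigma$. By (E3), the $\sigma$-labels of its vertices are distinct and form a clique in $F$. This proves that $\omega(G)\leq\omega(F)$.

Finally, $\pi_\sigma$ is constant on a $\sigma$-copy. By Claim~\ref{claim:two}, a $\sigma$-copy spans no edge of any other stage, so it induces a copy of $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:F}}

We first estimate the parameters. We have $\log|Z|=mr=r^2\log r+O(r)$ and $\log K=O(\log r)$. Since $|Q|=K^{r+1}rM^2|Z|$, it follows that
\begin{equation}
\log|Q|=r^2\log r+O(r\log r).
\end{equation}
The number of vertices of $G$ is $N_r:=(|Q||Z|)^r$, so
\begin{equation} \label{eq:Nr}
\log N_r=2r^3\log r+O(r^2\log r).
\end{equation}
Let $S$ be a set of vertices that contains no induced copy of $F$. By Lemma~\ref{lem:structure}, it contains no $\sigma$-copy. Lemma~\ref{lem:count} then gives $|S|\leq(f-1)^r(|Q|^r+KW|Z|)$, and hence
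\begin{equation} \label{eq:S}
\log|S|\leq r^3\log r+O(r^2\log r).
\end{equation}

Given a large $N$, let $r$ be the least integer with $N_r\geq N$. Let $G_N$ be the subgraph of $G$ induced by the first $N$ vertices in lexicographic order. Then $\omega(G_N)\leq\omega(F)$. As $N_{r-1}<N\leq N_r$, equation~\eqref{eq:Nr} shows that
\[
\log N=2r^3\log r+O(r^2\log r),
\]
and in particular $1/r=\Theta(\eps(N))$. By~\eqref{eq:S}, every set $S$ of vertices of $G_N$ without an induced copy of $F$ satisfies
\begin{equation}
\log|S|\leq\left(\frac12+O\left(\frac1r\right)\right)\log N=\left(\frac12+O(\eps(N))\right)\log N.
\end{equation}

It remains to check that the family is strongly explicit. The tuple that represents a vertex is recovered from its index by a mixed-radix expansion. To decide adjacency, we test (E1)--(E3) for each of the $K=(\log N)^{O(1)}$ stages. Each test uses $(\log N)^{O(1)}$ operations on integers with $O(\log N)$ bits.
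\qed

\section{Selecting an independent set in a $K_s$-free graph} \label{sec:Ks}

In this section we prove Theorem~\ref{thm:Ks}. Fix $r\geq2$, and let $s=64^r$ and $L=rs$. Let $k$ be sufficiently large and set $q=2^k$. We use the graphs of Section~\ref{sec:count} with
\[
F=K_2,\qquad Y=Z=\{0,1\}^k,\qquad B=r-1,
\]
and with the $k$ coordinate functions as the perfect family. A vertex is then a word of length $r$ over $Z$. For a stage $(b,j)$, the map $\pi_{b,j}$ is applied to the first $b$ letters, and the label is the $j$-th bit of the next letter. We shall choose maps $\pi_{b,j}\colon Z^b\to Z$, so that $W=q$.

A \emph{tree} is a set $T$ of nonempty words of length at most $r-1$ that is closed under taking nonempty initial segments. Let $T_b$ be the set of its words of length $b$, and define
\begin{equation}
c_b(T):=\sum_{j=1}^k\bigl(|T_b|-|\pi_{b,j}(T_b)|\bigr).
\end{equation}
We say that the maps $\pi_{b,j}$ are \emph{sparse} if $\sum_{b}c_b(T)\leq|T|$ for every tree $T$ with $|T|\leq L$.

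\begin{lemma} \label{lem:sparse}
Sparse maps can be found deterministically in time polynomial in $q$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Suppose first that the values $\pi_{b,j}(w)$ are uniform on $Z$ and $(2L+2)$-wise independent. There are at most $(nq)^n$ trees with $n$ words. Indeed, if the words are listed by length, then each one arises by appending a letter to the empty word or to an earlier word.

Let $T$ be a tree with $n\leq L$ words and $\sum_bc_b(T)\geq n+1$. For each stage $(b,j)$, join the words in each level set of $\pi_{b,j}$ on $T_b$ by a path. This gives $\sum_bc_b(T)$ equalities of the form $\pi_{b,j}(w)=\pi_{b,j}(w')$, which form a forest on the pairs $(j,w)$. In particular, some $n+1$ equalities that form a forest all hold. For a given $T$ there are at most $(kn^2)^{n+1}$ such forests. Each involves at most $2n+2$ values, and so its equalities hold with probability $q^{-n-1}$. Thus the maps fail to be sparse with probability at most
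\begin{equation}
\sum_{n=1}^L(nq)^n(kn^2)^{n+1}q^{-n-1}=O\left(k^{L+1}/q\right)<1.
\end{equation}

There are at most $krq^{r-1}\leq q^r$ pairs $(j,w)$, so we may identify them with distinct elements of the field of order $q^r$. Evaluate a uniformly random polynomial of degree less than $2L+2$ at these elements, and keep the first $k$ bits of each value. The resulting values are uniform and $(2L+2)$-wise independent. Hence some polynomial gives sparse maps. We find one by testing all $q^{r(2L+2)}$ polynomials against all trees with at most $L$ words.
\end{proof}

Call a set of words of length $r$ \emph{uniform} if, for each $b$, all its initial segments of length $b$ are shared by the same number of its words.

\begin{lemma} \label{lem:uniform}
Every nonempty set $C$ of words of length $r$ has a uniform subset $C'$ with $|C'|^2\geq4^{-r}|C|$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
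We prune $C$ for $b=r-1,\dots,0$ in turn. Before step $b$, all initial segments of length $b+1$ are shared by the same number of words. Put an initial segment of length $b$ in class $e\geq0$ if its number of continuations by one letter lies in $[2^e,2^{e+1})$. Since $\sum_{e\geq0}2^{-e-1}=1$, some class $e_b$ accounts for at least a $2^{-e_b-1}$ fraction of the current words. Keep only the segments in this class, and keep exactly $2^{e_b}$ continuations of each, together with all words that extend them. At least a $2^{-e_b-2}$ fraction of the words survives this step.

The final set $C'$ is uniform and has size $\prod_b2^{e_b}$. Therefore $|C'|\geq4^{-r}|C|/|C'|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Ks}}

Let $G$ be the graph defined by the maps from Lemma~\ref{lem:sparse}. It has $q^r$ vertices. For $F=K_2$ a $\sigma$-copy is just a $\sigma$-edge, so Lemma~\ref{lem:count} gives
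\begin{equation}
\alpha(G)\leq q+(r-1)kq^2\leq rkq^2.
\end{equation}

Suppose that $G$ has a clique of size $s=64^r$. By Lemma~\ref{lem:uniform}, it has a uniform clique $C'$ with $4^r\leq|C'|\leq s$. Let $T$ be the tree of nonempty proper initial segments of the words in $C'$. Then $|T|\leq L$. Write $n_b=|T_b|$ and $c_b=c_b(T)$.

Say that $v\in C'$ \emph{collides} at the stage $(b,j)$ if its initial segment of length $b$ has the same image under $\pi_{b,j}$ as another word of $T_b$. Let $d(v)$ be the number of stages at which $v$ collides, and let $\bar d$ be the average of $d(v)$ over $C'$. We estimate $\bar d$ in two ways.

For the lower bound we use the argument of Hansel~\cite{Han64}. Choose an independent random bit $\xi_\sigma$ for each stage $\sigma$. Say that $v$ survives if $\ell_\sigma(v)=\xi_\sigma$ for every stage $\sigma$ at which $v$ collides. The two ends of a $\sigma$-edge in $C'$ both collide at $\sigma$ and have different labels, so they cannot both survive. As $C'$ is a clique, at most one vertex survives. Hence $\sum_{v\in C'}2^{-d(v)}\leq1$, and by convexity
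\begin{equation} \label{eq:lower}
\bar d\geq\log|C'|\geq2r.
\end{equation}

For the upper bound, note that a level set of size $a\geq2$ contributes $a-1\geq a/2$ to $c_b$. Since $C'$ is uniform, each word of $T_b$ begins exactly a $1/n_b$ fraction of the words in $C'$. Thus
\[
\bar d\leq2\sum_{b=1}^{r-1}\frac{c_b}{n_b}.
\]
Applying sparseness to the trees $T_1\cup\dots\cup T_i$ shows that $\sum_{b\leq i}(c_b-n_b)\leq0$ for every $i\leq r-1$. The weights $1/n_b$ are positive and non-increasing, so partial summation gives $\sum_b(c_b-n_b)/n_b\leq0$. Therefore $\bar d\leq2(r-1)$, which contradicts~\eqref{eq:lower}. Hence $G$ is $K_s$-free.

Given a large $N$, take the least $k$ with $2^{kr}\geq N$, and output the subgraph of $G$ induced by the first $N$ vertices. Since $q<2N^{1/r}$, its independence number is $O(N^{2/r}\log N)$, and the running time is polynomial in $N$. For bounded $N$, the empty graph will do.
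\qed

\section{Further consequences} \label{sec:consequences}

Every graph on $N$ vertices with $\omega(G)\leq\omega(F)$ can be partitioned into $O(\sqrt N)$ sets that contain no copy of $F$. To see this, repeatedly remove a neighborhood or an independent set, as in the remark after Theorem~\ref{thm:F}. In particular, triangle-free graphs have chromatic number $O(\sqrt N)$. The explicit graphs of~\cite{Alo94} have chromatic number $\Omega(N^{1/3})$. Theorem~\ref{thm:triangle} and the inequality $\chi(G)\geq N/\alpha(G)$ give the optimal exponent.

\begin{corollary}
There is a strongly explicit family of triangle-free graphs on $N$ vertices with chromatic number $N^{1/2-o(1)}$.
\end{corollary}

More generally, Folkman~\cite{Fol70} proved that for every graph $F$ and every number $c$ of colors, there is a graph with the same clique number as $F$ in which every $c$-coloring of the vertices yields a monochromatic copy of $F$. By the partition above, such a graph has $\Omega(c^2)$ vertices. We match this exponent explicitly, with induced copies.

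\begin{corollary} \label{cor:folkman}
Fix a graph $F$ with at least one edge. For every $c$ there is a graph on $c^{2+o(1)}$ vertices, with clique number $\omega(F)$, in which every $c$-coloring of the vertices yields a monochromatic induced copy of $F$. These graphs can be chosen from a strongly explicit family.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:folkman}]
Take the graph $G_N$ from Theorem~\ref{thm:F}, where $N$ is the least sufficiently large integer with $N^{1/2-C\eps(N)}\geq c$. Then $N=c^{2+o(1)}$. The largest color class has at least $N/c\geq N^{1/2+C\eps(N)}$ vertices, so it contains an induced copy of $F$.
\end{proof}

Two gaps remain. Theorem~\ref{thm:triangle} exceeds the optimal order $\sqrt{N\log N}$ by a factor $N^{o(1)}$, and we do not know whether an explicit construction can reduce this to a polylogarithmic factor. We also do not know whether the exponent in Theorem~\ref{thm:Ks} can be made polynomial in $s$.

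\begin{thebibliography}{99}

\bibitem{AKS80} M. Ajtai, J. Koml\'os, and E. Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} \textbf{29} (1980), 354--360.

\bibitem{Alo94} N. Alon, Explicit Ramsey graphs and orthonormal labelings, \emph{Electron. J. Combin.} \textbf{1} (1994), R12.

\bibitem{AP01} N. Alon and P. Pudl\'ak, Constructive lower bounds for off-diagonal Ramsey numbers, \emph{Israel J. Math.} \textbf{122} (2001), 243--251.

\bibitem{BCDL} J. Balogh, F. C. Clemen, A. Dumitrescu, and D. Liu, Subset selection problems in planar point sets, arXiv preprint, 2024.

\bibitem{BS18} J. Balogh and J. Solymosi, On the number of points in general position in the plane, \emph{Discrete Anal.} (2018), Paper No.~16.

\bibitem{Beh46} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{32} (1946), 331--332.

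\bibitem{CCD93} F. R. K. Chung, R. Cleve, and P. Dagum, A note on constructive lower bounds for the Ramsey numbers $R(3,t)$, \emph{J. Combin. Theory Ser. B} \textbf{57} (1993), 150--155.

\bibitem{CG98} F. Chung and R. Graham, \emph{Erd\H{o}s on Graphs: His Legacy of Unsolved Problems}, A K Peters, 1998.

\bibitem{CPR00} B. Codenotti, P. Pudl\'ak, and G. Resta, Some structural properties of low-rank matrices related to computational complexity, \emph{Theoret. Comput. Sci.} \textbf{235} (2000), 89--107.

\bibitem{DRR14} A. Dudek, T. Retter, and V. R\"odl, On generalized Ramsey numbers of Erd\H{o}s and Rogers, \emph{J. Combin. Theory Ser. B} \textbf{109} (2014), 213--227.

\bibitem{DR11} A. Dudek and V. R\"odl, On $K_s$-free subgraphs in $K_{s+k}$-free graphs and vertex Folkman numbers, \emph{Combinatorica} \textbf{31} (2011), 39--53.

\bibitem{Erd66} P. Erd\H{o}s, On the construction of certain graphs, \emph{J. Combin. Theory} \textbf{1} (1966), 149--153.

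\bibitem{ER62} P. Erd\H{o}s and C. A. Rogers, The construction of certain graphs, \emph{Canad. J. Math.} \textbf{14} (1962), 702--707.

\bibitem{Fol70} J. Folkman, Graphs with monochromatic complete subgraphs in every edge coloring, \emph{SIAM J. Appl. Math.} \textbf{18} (1970), 19--24.

\bibitem{Han64} G. Hansel, Nombre minimal de contacts de fermeture n\'ecessaires pour r\'ealiser une fonction bool\'eenne sym\'etrique de $n$ variables, \emph{C. R. Acad. Sci. Paris} \textbf{258} (1964), 6037--6040.

\bibitem{IM} F. Ihringer and S. Mattheus, preprint on an algebraic construction of off-diagonal Ramsey graphs.

\bibitem{KK81} B. S. Kashin and S. V. Konyagin, On systems of vectors in a Hilbert space, \emph{Trudy Mat. Inst. Steklov} \textbf{157} (1981), 64--67.

\bibitem{Kim95} J. H. Kim, The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$, \emph{Random Structures Algorithms} \textbf{7} (1995), 173--207.

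\bibitem{KPR10} A. Kostochka, P. Pudl\'ak, and V. R\"odl, Some constructive bounds on Ramsey numbers, \emph{J. Combin. Theory Ser. B} \textbf{100} (2010), 439--445.

\bibitem{Lov79} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} \textbf{25} (1979), 1--7.

\bibitem{MV24} D. Mubayi and J. Verstraete, Erd\H{o}s--Rogers functions for arbitrary pairs of graphs, arXiv preprint, 2024.

\bibitem{RS78} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, \emph{Colloq. Math. Soc. J\'anos Bolyai} \textbf{18} (1978), 939--945.

\bibitem{SU05} R. Shaltiel and C. Umans, Simple extractors for all min-entropies and a new pseudorandom generator, \emph{J. ACM} \textbf{52} (2005), 172--216.

\bibitem{ST21} A. Suk and I. Tomon, Hasse diagrams with large chromatic number, \emph{Bull. Lond. Math. Soc.} \textbf{53} (2021), 747--758.

\bibitem{Wol13} G. Wolfovitz, $K_4$-free graphs without large induced triangle-free subgraphs, \emph{Combinatorica} \textbf{33} (2013), 623--631.

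\end{thebibliography}

\end{document}
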